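# The Fock–Goncharov duality for decorated local systems on punctured surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the upper cluster algebra of the moduli space of decorated $G$-local systems on a closed surface with at least two punctures (at least four in genus zero), and show that it is finitely generated. For $G=\mathrm{SL}_n$ we deduce that the theta functions form a basis of this algebra, which is the full Fock–Goncharov conjecture for these spaces.

## 1 Introduction

**1.1 Backgrounds.** Let $G$ be a simple, simply connected complex group, with Borel subgroup $B=HU$ and Weyl group $W$. Let $S$ be a closed oriented surface of genus $g$ with $p$ punctures. Fock and Goncharov [FG06] attach two moduli spaces to these data. The space $\mathcal A=\mathcal A_{G,S}$ classifies twisted $G$-local systems with an invariant point of $G/U$ at each puncture. The space $\mathcal X_{G^\vee,S}$ classifies local systems for the Langlands dual group with an invariant flag at each puncture. Both carry cluster structures, constructed in [FG06] in type A and in [GS19] in general.

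The duality conjecture [FG06, FG09] predicts that the integral tropical points of either space index a canonical basis of the universally Laurent functions on the other. Gross, Hacking, Keel and Kontsevich [GHKK] construct the candidates, called theta functions. The statement that these form a basis is their *full Fock–Goncharov conjecture*.

By [GHKK] and a theorem of Goncharov and Shen [GS18], the conjecture holds in type A for the $\mathcal X$-space, and for the $\mathcal A$-space with principal or very general coefficients. This leaves out $\mathcal A$ itself. Each puncture contributes to the kernel of the exchange matrix, and for a degenerate exchange matrix new universally Laurent functions can appear when the coefficients are set to $1$, cf. [GHK]. The specialized theta functions are linearly independent by [CMMM]. The question is whether they span.

For $G=\mathrm{SL}_2$, this question is treated by Mandel and Qin [MQ] for surfaces with boundary, and by Li [Li] for closed surfaces with several punctures. In higher rank, Ishibashi, Oya and Shen [IOS] identify the upper cluster algebra for surfaces without punctures, and Fraser and Pylyavskyy [FP] study the combinatorics at punctures. To our knowledge, neither the spanning property nor finite generation was known for general closed punctured surfaces in higher rank.

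Our approach comes from a different subject. The Weyl group acts on the ring of functions on $T^*(G/U)=G\times_U\mathfrak b$, although not on this variety itself [GR, GK]. For $G=\mathrm{SL}_n$, Wang [Wa] explains this action by means of *DKS type varieties*, named after [DKS]. In their definition the determinant lines are trivialized and the central part of the moment map is left free. The reflections are defined only on open subsets. These subsets have complements of codimension two in a complete intersection, so the reflections act on regular functions.

**1.2 Main results.** We assume that

$$\operatorname{rank}G\ge 2,\qquad p\ge 2,\qquad p\ge4\ \text{ if }g=0. \tag{1.1}$$

Let $\mathrm{up}(\mathcal A)$ be the upper cluster algebra of $\mathcal A$, without coefficients, and let $\mathcal O(\mathcal A)$ be the ring of regular functions on the moduli stack. Rescaling the decorations grades both rings by $p$-tuples of weights. Goncharov and Shen define a birational action of $W^p$ on $\mathcal A$. Finally, let $\mathcal R\subseteq\mathcal O(\mathcal A)$ be the image of

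$$\mathcal O\big(G^{2g+p}\times(G/U)^p\big)^G,$$

the ring of polynomial invariants of the monodromies and the decorations.

**1.2.1 Theorem** (= Theorem 4.2.1). *Under (1.1),*

$$\mathrm{up}(\mathcal A)=\sum_{w\in W^p}w^*\mathcal R=\bigcap_{w\in W^p}w^*\mathcal O(\mathcal A).$$

*In particular, $\mathrm{up}(\mathcal A)$ is finitely generated.*

For $\mathrm{SL}_n$, classical invariant theory shows that $\mathcal R$ is spanned by the functions attached to webs on $S$. The first equality then says that $\mathrm{up}(\mathcal A)$ is spanned by webs tagged with a Weyl group element at each puncture.

**1.2.2 Theorem** (= Theorem 4.3.1). *Assume (1.1) and let $G=\mathrm{SL}_n$. The theta functions, indexed by $\mathcal X_{\mathrm{PGL}_n,S}(\mathbb Z^t)$, form a basis of $\mathrm{up}(\mathcal A)$. The corresponding statement holds for every $G$ for which the exchange matrix has a reddening sequence.*

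A reddening sequence is also the input of the known proof of the conjecture with principal coefficients. We do not construct one outside type A. Remark 4.3.3 discusses the surfaces excluded by (1.1).

Following the pattern of [Wa], we free the eigenvalues of the monodromies and keep the decorations. The result is a family $\widetilde{\mathcal A}\to H^p$ with special fibre $\mathcal A$. Its local model $G\times_UB$ is the multiplicative analogue of $T^*(G/U)$.

We show that every fibre is a local complete intersection, covered up to codimension two by explicit open sets. Extension of functions then identifies $\mathcal O(\widetilde{\mathcal A})$ with an upper cluster algebra of full rank. A function on $\mathcal A$ extends to $\widetilde{\mathcal A}$ whenever its weight is dominant, and the Weyl group moves every weight into the dominant chamber.

Several ingredients have precedents. Covering by quadrilaterals is used in [Sh, IOS]. Our strata are built from Deodhar's cells [De, MR] and are close to those of Mellit [Me]. In rank one, the family is related to the opened surfaces of Fomin and Thurston [FT]. Ginzburg and Riche [GR] use the reduction to dominant weights to prove finite generation for $T^*(G/U)$.

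**1.3 An outline of the paper.** Section 2 states the known results that we use. Section 3 introduces $\widetilde{\mathcal A}$, proves the dimension estimate and compares functions on $\widetilde{\mathcal A}$ and $\mathcal A$. Section 4 applies the Weyl group action and proves the two theorems.

## 2 Cluster structures on moduli spaces

**2.1** We work over $\mathbb C$. Put

$$r=\operatorname{rank}G,\qquad N=\ell(w_0),\qquad d=2g-2+p .$$

Thus $\dim G=2N+r$ and $d\ge2$. An ideal triangulation of $S$ has $2d$ triangles and $3d$ edges.

We write $e_i(\tau),f_i(\tau)$ for the positive and negative simple root subgroups. We write $\bar w$ for the standard lift of $w\in W$, and $s_G=\bar w_0^{\,2}$, a central element. Points of $G/U$ are called *decorated flags*. The torus $H$ rescales them from the right, and the weights occurring in $\mathcal O(G/U)$ are the dominant ones.

**2.2 A review of cluster algebras.** A seed $\mathbf s$ consists of mutable variables $x_k$, $k\in I$, some frozen variables, and Laurent monomials

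$$\hat y_k=(\text{frozen monomial})\cdot\prod_{l\in I}x_l^{\varepsilon_{kl}},$$

where $\varepsilon$ is skew-symmetrizable. Frozen variables are always inverted. The seed has *full rank* if the $\hat y_k$ are multiplicatively independent.

For $J\subseteq I$, let $\mathrm{up}_J(\mathbf s)$ be the intersection of the Laurent rings of all seeds obtained by mutations at indices in $J$. Put $\mathrm{up}(\mathbf s)=\mathrm{up}_I(\mathbf s)$. By the mutation rule, these rings do not change if we multiply the $x_k$ by frozen monomials and keep the functions $\hat y_k$ fixed. We need two further facts.

**(C1)** If $\mathbf s$ has full rank, then $\mathrm{up}(\mathbf s)=\bigcap_{k\in I}\mathrm{up}_{\{k\}}(\mathbf s)$ [BFZ, Corollary 1.9].

**(C2)** Suppose that $\varepsilon$ has a reddening sequence. For $m\in\mathbb Z^I$, the theta function

$$\vartheta_m=x^mF_m(\hat y)$$

lies in $\mathrm{up}(\mathbf s)$. Here $F_m$ is a polynomial with nonnegative coefficients and constant term $1$, depending only on $m$ and $\varepsilon$. If $\mathbf s$ has full rank, the $\vartheta_m$ form a basis of $\mathrm{up}(\mathbf s)$ over the Laurent ring of the frozen variables. If there are no frozen variables, each cluster automorphism permutes the family $(\vartheta_m)$ through a bijection of the index set. See [GHKK], in particular Theorem 0.3 and §8, and [Qi].

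The seed identifies $\mathbb Z^I$ with the set of integral tropical points of the dual cluster variety.

**2.3 The construction of Fock, Goncharov and Shen.** A twisted local system is a $G$-local system on the punctured tangent bundle of $S$ with monodromy $s_G$ around the fibre. Choosing generators of the fundamental group gives

$$\mathcal A=\Big[\Big\{(a_i,b_i,M_j,A_j)\ \Big|\ \prod_{i=1}^g[a_i,b_i]\prod_{j=1}^pM_j=z,\quad M_jA_j=A_j\Big\}\Big/G\Big].$$

Here $a_i,b_i,M_j\in G$ and $A_j\in G/U$, and $z\in\{1,s_G\}$ is fixed.

Put $\mathrm{Conf}_k=[(G/U)^k/G]$. Let $\mathrm{Conf}^\times_k$ be the open part on which cyclically consecutive flags are opposite. It is a smooth irreducible variety, and $\mathrm{Conf}_2^\times\simeq H$.

Choose an ideal triangulation without self-folded triangles. In each triangle, choose a vertex and a reduced word for $w_0$. These data define a seed $\mathbf s$ for $\mathcal A$ with no frozen variables, and $\mathrm{up}(\mathcal A)=\mathrm{up}(\mathbf s)$ by definition. For $\mathrm{SL}_n$ we take the standard word, which gives the seed of [FG06]. For general $G$ the construction is in [GS19] and is reviewed in [IOS]. It has the following properties.

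**(G1)** A triangle carries $r$ variables on each side, which are coordinates on $\mathrm{Conf}_2^\times$, and $N-r$ variables inside. Let $F,F',F''$ be its flags, with $F$ at the chosen vertex. Consider the locus where $F',F''$ are opposite and every flag in the gallery from $F'$ to $F''$ given by the chosen word is opposite to $F$. The variables identify this locus with a torus, which we call the *chart* of the triangle.

**(G2)** The seed of a triangulated polygon or surface is obtained by amalgamating the seeds of its triangles. For a quadrilateral with its sides frozen, the upper cluster algebra is $\mathcal O(\mathrm{Conf}_4^\times)$. This is a case of the results of [IOS]; see also [BFZ, SW].

**(G3)** All variables are homogeneous under rescaling of the decorations. If $k$ is interior to a polygon, then $\hat y_k$ depends only on the undecorated flags of that polygon. The $\hat y_k$, $k\in I$, are the pullbacks of a system of birational coordinates on $\mathcal X_{G^{\mathrm{ad}},S}$.

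**(G4)** Write $A_j=\gamma U$, and let $\mathcal W_{j,i}$ be the $\alpha_i$-coordinate of $\gamma^{-1}M_j\gamma\in U$. The substitutions

$$s_{j,i}:\ A_j\longmapsto A_j\cdot\alpha_i^\vee(\mathcal W_{j,i})$$

generate a birational action of $W^p$ on $\mathcal A$. Under (1.1), this action is by cluster automorphisms. This is proved in [GS18] for $\mathrm{SL}_n$ and in [GS19] in general.

**(G5)** For $G=\mathrm{SL}_n$, under (1.1), the Donaldson–Thomas transformation is a cluster transformation [GS18]. Equivalently, $\varepsilon$ has a reddening sequence.

The function $\mathcal W_{j,i}$ has weight $-\alpha_i$ at the $j$-th puncture and weight zero elsewhere. If $f$ has weight $\lambda=(\lambda_1,\dots,\lambda_p)$, then

$$s_{j,i}^*f=f\cdot\mathcal W_{j,i}^{\langle\lambda_j,\alpha_i^\vee\rangle} \tag{2.1}$$

has weight $s_{j,i}\lambda$.

**2.4 The choice of a triangulation.** We want the four sides of each quadrilateral to be distinct edges of $S$.

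**2.4.1 Lemma.** *If $p\ge1$ and $d\ge2$, then $S$ has an ideal triangulation whose dual graph has no loops and no multiple edges.*

*Proof.* We need a connected simple trivalent ribbon graph of genus $g$ with $p$ faces. Two operations preserve simplicity.

(a) Replacing a vertex by a small triangle changes $(g,p)$ to $(g,p+1)$.

(b) Reversing the cyclic order at a vertex where three distinct faces meet merges these faces. It changes $(g,p)$ to $(g+1,p-2)$.

The tetrahedron has type $(0,4)$, and (b) turns it into a graph of type $(1,2)$. If $p\ge2$, some edge separates two distinct faces. Applying (a) at one of its ends creates a vertex to which (b) applies, so we can pass from $(g,p)$ to $(g+1,p-1)$. These moves reach every required type. ∎

We fix such a triangulation. For an edge $E$, let $Q_E$ be the quadrilateral with diagonal $E$. Let $I_E\subseteq I$ index its variables, and let $J_E\subseteq I_E$ index those which are not on its sides. The sets $J_E$ cover $I$.

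## 3 A DKS type moduli space and its functions

**3.1** This section studies a deformation of $\mathcal A$. The Weyl group action is not used yet. The two results needed later are Propositions 3.5.1 and 3.6.1, and both rest on the dimension estimate in §3.4.

**3.2 The DKS type moduli space.** Let

$$D=G\times_UB=\{(A,M)\in G/U\times G\mid M\text{ fixes the flag under }A\}.$$

Define $\mu:D\to H$ by $MA=A\cdot\mu(A,M)$. On the smooth variety $\widehat Y=G^{2g}\times D^p$ we have the maps

$$\mathsf m=\prod_i[a_i,b_i]\prod_jM_j:\widehat Y\to G,\qquad \mu=(\mu_1,\dots,\mu_p):\widehat Y\to H^p .$$

**3.2.1 Definition.** The *DKS type moduli space* is $\widetilde{\mathcal A}=[\mathsf m^{-1}(z)/G]$. For $t\in H^p$, we denote the fibre of $\mu:\widetilde{\mathcal A}\to H^p$ over $t$ by $\mathcal A_t$.

Thus $\mathcal A_1=\mathcal A$. The torus $H^p$ acts on $\widetilde{\mathcal A}$ by rescaling the decorations, and $\mu$ is invariant.

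We now describe $\mathcal A_t$ by gluing. Transport $A_j$ once around the $j$-th puncture. This gives a decorated flag at every corner there. Consecutive corners receive the same decoration, except at one place, where the two differ by $t_j$. Since $S$ retracts onto the dual graph, an object of $\mathcal A_t$ amounts to the following data:

1. an object of $\mathrm{Conf}_3$ for each triangle;
2. for each edge, an isomorphism between the two induced objects of $\mathrm{Conf}_2$, after a prescribed rescaling of their decorations.

The rescalings are fixed products of powers of the $t_j$ and $s_G$. The description holds in families. At $t=1$ it is the usual description of $\mathcal A$.

For $k\in I$, choose a triangle containing $k$, and let $\tilde x_k$ be the pullback to $\widetilde{\mathcal A}$ of the corresponding variable. By (G3), another choice multiplies $\tilde x_k$ by a character of $H^p$ evaluated on $\mu$.

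Let $\widetilde{\mathcal A}^E$ be the open substack on which $Q_E$ gives a point of $\mathrm{Conf}_4^\times$ and every other triangle lies in its chart. A pair of opposite decorated flags has trivial stabilizer. So gluing along an edge other than $E$ just matches the variables on that edge. By Lemma 2.4.1, each side of $Q_E$ is glued to a triangle outside $Q_E$. Hence (G1) gives an isomorphism over $H^p$,

$$\widetilde{\mathcal A}^E\simeq H^p\times\mathrm{Conf}_4^\times\times(\mathbb C^\times)^{I\setminus I_E}. \tag{3.1}$$

Put $\widetilde{\mathcal A}^\circ=\bigcup_E\widetilde{\mathcal A}^E$ and $\mathcal A_t^\circ=\mathcal A_t\cap\widetilde{\mathcal A}^\circ$. All the sets (3.1) contain the torus with coordinates $\mu$ and $\tilde x_k$. Therefore $\mathcal A_t^\circ$ is smooth and irreducible, of dimension

$$|I|=3dr+2d(N-r)=d\dim G .$$

**3.3 Some results on triples of flags.** A pair of decorated flags is $G$-equivalent to $(U,\nu U)$ for a unique $\nu\in N_G(H)$. We call $\nu$ its *invariant*. The image $w\in W$ of $\nu$ is the relative position of the pair, and the stabilizer of the pair has dimension $N-\ell(w)$.

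Fix a reduced word for every element of $W$, using for $w_0$ the word chosen for the triangle under consideration. Let $(A,A',A'')$ be a triple with underlying flags $F,F',F''$. Let $v=s_{i_1}\cdots s_{i_\ell}$ be the position of $(F',F'')$. There is a unique gallery

$$F'=F_0,\ F_1,\ \dots,\ F_\ell=F''$$

with steps $s_{i_1},\dots,s_{i_\ell}$. Let $\sigma_q$ be the position of $(F,F_q)$. We call $(v;\sigma_0,\dots,\sigma_\ell)$ the *type* of the triple.

The step $q$ is *stationary* if $\sigma_q=\sigma_{q-1}$. Otherwise $\sigma_q=\sigma_{q-1}s_{i_q}$, and the step goes up or down in the Bruhat order. Let $a$ be the number of stationary steps. Let $H'\subseteq H$ be the subtorus generated by the coroots $\sigma_q\alpha_{i_q}^\vee$ of these steps. We attach three numbers to the type:

$$\delta=N-a,\qquad\kappa=r-\dim H',\qquad L=\ell(\sigma_0)+\ell(v)+\ell(\sigma_\ell).$$

**3.3.1 Lemma.** *Fix a type that occurs.*

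1. *If the invariants of two sides are given, the possible invariants of the third side form a set of dimension at most $r-\kappa$.*
2. *If all three invariants are given, the corresponding substack of $\mathrm{Conf}_3$ has dimension at most $\frac12(L-N-\delta)-r+\kappa$.*
3. *If $\delta=0$, the triple lies in the chart. If $\delta$ is odd, some side has position different from $w_0$.*

*Proof.* Let the invariants of $(A,A')$ and $(A',A'')$ be $h\bar\sigma_0$ and $\bar vh'$, where $h,h'\in H$. Normalize $A=U$ and $A'=h\bar\sigma_0U$. Then

$$A''=h\bar\sigma_0\,\gamma_1\cdots\gamma_\ell\,h'U,\qquad\gamma_q=e_{i_q}(c_q)\bar s_{i_q},$$

for a unique $(c_q)\in\mathbb C^\ell$. Moreover $F_q=h\bar\sigma_0\gamma_1\cdots\gamma_qB$.

Suppose inductively that $\bar\sigma_0\gamma_1\cdots\gamma_{q-1}\in U\eta\,\bar\sigma u$, where $\sigma=\sigma_{q-1}$, and where $\eta\in H$ and $u\in U$ depend regularly on the earlier parameters. Put $i=i_q$. We can write $u\gamma_q=e_i(\tau_q)\bar s_iu'$ with $u'\in U$, where $\tau_q-c_q$ depends only on $u$. There are three cases.

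- If $\sigma s_i>\sigma$, then $\bar\sigma e_i(\tau_q)\in U\bar\sigma$. The step goes up for every $\tau_q$, and $\eta$ is unchanged.
- If $\sigma s_i<\sigma$ and $\tau_q=0$, the step goes down, and $\eta$ is multiplied by a constant.
- If $\sigma s_i<\sigma$ and $\tau_q\ne0$, we use
$$e_i(\tau)\bar s_i=f_i(\tau^{-1})\,\alpha_i^\vee(\tau)\,e_i(-\tau^{-1}),\qquad\bar\sigma f_i(\tau^{-1})\in U\bar\sigma .$$
The step is stationary, and $\eta$ is multiplied by $(\sigma\alpha_i^\vee)(\tau_q)$.

Let $b$ be the number of upward steps. The choices of $A''$ of the given type are thus parametrized by $(\mathbb C^\times)^a\times\mathbb C^b$. The invariant of $(A,A'')$ is $h''\bar\sigma_\ell$, where

$$h''=\eta_0\cdot h\cdot\sigma_\ell(h')\cdot\prod_{q\text{ stationary}}(\sigma_q\alpha_{i_q}^\vee)(\tau_q) \tag{3.2}$$

and $\eta_0\in H$ depends only on the type. This proves (1).

Fixing $h''$ in (3.2) lowers the dimension by $r-\kappa$. Dividing by the stabilizer of $(A,A')$ leaves dimension

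$$a+b-(r-\kappa)-\big(N-\ell(\sigma_0)\big).$$

There are $\ell(v)-a-b$ downward steps, so $\ell(\sigma_\ell)-\ell(\sigma_0)=a+2b-\ell(v)$. Equivalently,

$$2\big(a+b+\ell(\sigma_0)\big)=a+L. \tag{3.3}$$

Substituting gives (2).

If $\delta=0$, then $v=w_0$ and all steps are stationary. Hence $\sigma_0s_i<\sigma_0$ for every $i$, so all $\sigma_q$ equal $w_0$. By (G1), the triple lies in the chart. If all three sides have position $w_0$, then $L=3N$, and (3.3) shows that $\delta$ is even. This proves (3). ∎

**3.3.2 Lemma.** *We have $\kappa\le\delta$. If $\delta=1$, then $\kappa=0$.*

*Proof.* We have $\sigma_q\alpha_{i_q}^\vee=\pm\sigma_{q-1}\alpha_{i_q}^\vee$, and $\sigma_0^{-1}\sigma_{q-1}$ lies in the group generated by $s_{i_1},\dots,s_{i_{q-1}}$. By induction on $q$, the coroots of all the steps span the same space as the $\sigma_0\alpha_{i_q}^\vee$. Its dimension is the number $r'$ of distinct letters in the word for $v$. Discarding the non-stationary steps gives

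$$\kappa\le(r-r')+(\ell(v)-a).$$

The word for $v$ extends to a reduced word for $w_0$, which contains all $r$ letters. So $r-r'\le N-\ell(v)$, and $\kappa\le\delta$.

Now let $\delta=1$. Append a letter if necessary to obtain a reduced word for $w_0$. All its positions except one, say $q_0$, are stationary steps. Put $i=i_{q_0}$. After applying $\sigma_0^{-1}$, the stationary coroots are

$$\alpha_{i_q}^\vee\quad(q<q_0),\qquad s_i\alpha_{i_q}^\vee\quad(q>q_0).$$

Together with $\alpha_i^\vee$ they span the Cartan subalgebra. So it suffices to show that their span contains $\alpha_i^\vee$.

This is clear if the letter $i$ occurs at another position. Otherwise choose a neighbour $i'$ of $i$ in the Dynkin diagram, which exists because $r\ge2$. Both $s_{i'}s_i$ and $s_is_{i'}$ lie below $w_0$. By the subword property, $i'$ occurs both before and after $q_0$. The span therefore contains $s_i\alpha_{i'}^\vee-\alpha_{i'}^\vee$, a nonzero multiple of $\alpha_i^\vee$. ∎

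**3.4 Properties of the fibres.** An estimate on the total space would not be enough, since a closed subset of codimension two could meet the special fibre in a divisor. We therefore work in each fibre.

**3.4.1 Proposition.** *For every $t\in H^p$,*

$$\dim(\mathcal A_t\setminus\mathcal A_t^\circ)\le d\dim G-2 .$$

*Proof.* Stratify $\mathcal A_t$ by the types of all triangles. There are finitely many strata. Fix one, with numbers $\delta_\Delta,\kappa_\Delta,L_\Delta$ for each triangle $\Delta$. Let $\ell_E$ be the length of the position along the edge $E$. Choose $\Delta_0$ so that $\kappa_0=\kappa_{\Delta_0}$ is minimal.

*Step 1: the invariants of the edges.* Choose a spanning tree of the dual graph with root $\Delta_0$. The invariants of the $d+1$ edges outside the tree contribute at most $(d+1)r$ parameters. Now proceed from the leaves to the root. At a triangle $\Delta\ne\Delta_0$, the invariants of two sides are already chosen. By Lemma 3.3.1(1), the side towards the root contributes at most $r-\kappa_\Delta$ parameters. So the possible collections of invariants have dimension at most

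$$3dr-\sum_{\Delta\ne\Delta_0}\kappa_\Delta. \tag{3.4}$$

*Step 2: the dimension of the stratum.* Fix all the invariants. By Lemma 3.3.1(2) and the identity $\sum_\Delta L_\Delta=2\sum_E\ell_E$, the triangles contribute at most

$$\sum_E\ell_E-dN-\tfrac12\sum_\Delta\delta_\Delta-2dr+\sum_\Delta\kappa_\Delta. \tag{3.5}$$

The gluings along $E$ form a torsor under a group of dimension $N-\ell_E$. Together they contribute

$$3dN-\sum_E\ell_E. \tag{3.6}$$

Adding (3.4), (3.5) and (3.6), we find that the stratum has dimension at most

$$d\dim G-\Big(\tfrac12\sum_\Delta\delta_\Delta-\kappa_0\Big). \tag{3.7}$$

*Step 3: the large strata.* Suppose $\kappa_0\ge1$, and put $c=\max(\kappa_0,2)$. Lemma 3.3.2 gives $\delta_\Delta\ge c$ for every $\Delta$. The bracket in (3.7) is then at least $dc-c\ge2$.

Suppose $\kappa_0=0$ and $\sum\delta_\Delta\ge3$. The bracket is at least $3/2$. Dimensions are integers, so the required bound holds again.

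It remains to show that a stratum with $\sum\delta_\Delta\le2$ lies in $\mathcal A_t^\circ$. By Lemma 3.3.1(3), a triangle with $\delta_\Delta=0$ lies in its chart, and in particular its three sides have position $w_0$.

If at most one triangle has $\delta_\Delta>0$, then every edge has position $w_0$. The stratum lies in $\widetilde{\mathcal A}^E$ for any $Q_E$ containing that triangle.

Otherwise exactly two triangles have $\delta_\Delta=1$. By Lemma 3.3.1(3), the first has a side $E$ whose position is not $w_0$. The triangle across $E$ must be the second one. The four sides of $Q_E$ border other triangles, so they have position $w_0$. The stratum lies in $\widetilde{\mathcal A}^E$. ∎

**3.4.2 Corollary.** *The map $(\mathsf m,\mu):\widehat Y\to G\times H^p$ is flat at every point of $\mathsf m^{-1}(z)$. The stacks $\widetilde{\mathcal A}$ and $\mathcal A$ are normal and irreducible, and*

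$$\mathcal O(\widetilde{\mathcal A})=\bigcap_E\mathcal O(\widetilde{\mathcal A}^E),\qquad\mathcal O(\mathcal A)=\bigcap_E\mathcal O(\mathcal A\cap\widetilde{\mathcal A}^E).$$

*Proof.* Every component of a fibre of $(\mathsf m,\mu)$ has dimension at least

$$\dim\widehat Y-\dim G-pr=(d+1)\dim G .$$

Consider the fibre over $(z,t)$. The preimage of $\mathcal A_t^\circ$ is smooth and irreducible of exactly this dimension. By Proposition 3.4.1, the dimension of its complement is smaller by at least two. So the fibre is irreducible of the expected dimension. Since source and target are smooth, flatness follows.

Hence $\mathsf m^{-1}(z)$ and its fibres over $H^p$ are local complete intersections, and thus Cohen–Macaulay. Each has a smooth irreducible open subset whose complement has codimension at least two. They are therefore normal and irreducible, and regular functions extend from these subsets. Now take $G$-invariants. ∎

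**3.5 The cluster structure on $\widetilde{\mathcal A}$.** Take the $\tilde x_k$ as mutable variables. Take the $pr$ functions $\omega_i(\mu_j)$ as frozen variables, where the $\omega_i$ are the fundamental weights. Let $\hat y_k$ be the pullback of the $k$-th coordinate of $\mathcal X_{G^{\mathrm{ad}},S}$. Computing it in a quadrilateral with $k\in J_E$, we see from (G3) that

$$\hat y_k=(\text{frozen monomial})\cdot\prod_l\tilde x_l^{\varepsilon_{kl}} .$$

This defines a seed $\tilde{\mathbf s}$, which becomes $\mathbf s$ at $\mu=1$.

The seed $\tilde{\mathbf s}$ has full rank. Indeed, $\pi_1(S)$ is free, so every framed $G^{\mathrm{ad}}$-local system lifts to a point of $\widetilde{\mathcal A}$. Hence the $\hat y_k$ are algebraically independent.

**3.5.1 Proposition.** *We have $\mathcal O(\widetilde{\mathcal A})=\mathrm{up}(\tilde{\mathbf s})$, and*

$$\mathcal O(\widetilde{\mathcal A})|_{\mathcal A}\subseteq\mathrm{up}(\mathcal A)\subseteq\mathcal O(\mathcal A).$$

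*Proof.* Under (3.1), the variables of the quadrilateral are the $\tilde x_k$, $k\in I_E$, up to frozen monomials. The functions $\hat y_k$, $k\in J_E$, agree. So (G2) gives

$$\mathcal O(\widetilde{\mathcal A}^E)=\mathrm{up}_{J_E}(\tilde{\mathbf s}),\qquad\mathcal O(\mathcal A\cap\widetilde{\mathcal A}^E)=\mathrm{up}_{J_E}(\mathbf s).$$

The second equality and Corollary 3.4.2 give $\mathrm{up}(\mathcal A)\subseteq\mathcal O(\mathcal A)$. Since the $J_E$ cover $I$, the first equality gives

$$\mathrm{up}(\tilde{\mathbf s})\subseteq\bigcap_E\mathrm{up}_{J_E}(\tilde{\mathbf s})=\mathcal O(\widetilde{\mathcal A})\subseteq\bigcap_k\mathrm{up}_{\{k\}}(\tilde{\mathbf s}).$$

The two ends agree by (C1).

Finally, setting the frozen variables to $1$ commutes with mutation. It therefore maps $\mathrm{up}(\tilde{\mathbf s})$ into $\mathrm{up}(\mathbf s)$. ∎

**3.6 Functions of dominant weight.** We call $\lambda=(\lambda_1,\dots,\lambda_p)$ dominant if every $\lambda_j$ is dominant. Let $\mathfrak a\subset\mathcal O(H^p)$ be the ideal of the point $1$.

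**3.6.1 Proposition.** *For dominant $\lambda$, restriction gives an isomorphism*

$$\mathcal O(\widetilde{\mathcal A})_\lambda\big/\mathfrak a\,\mathcal O(\widetilde{\mathcal A})_\lambda\ \simeq\ \mathcal O(\mathcal A)_\lambda .$$

*Moreover $\mathcal O(\mathcal A)_\lambda=\mathcal R_\lambda$.*

*Proof.* The quotient $D/H$ is the Grothendieck–Springer variety $\widetilde G=G\times_BB$. Functions of weight $\lambda_j$ on $D$ are sections of a line bundle $\mathcal L_{\lambda_j}$ on $\widetilde G$. This bundle is pulled back from a globally generated bundle on $G/B$.

The variety $\widetilde G$ is smooth with trivial canonical bundle, and $\widetilde G\to G$ is projective and generically finite. Since $G$ is affine, the relative Kawamata–Viehweg theorem gives

$$H^q(\widetilde G,\mathcal L_{\lambda_j})=0\qquad(q>0).$$

Put $Y=\widehat Y/H^p=G^{2g}\times\widetilde G^p$, and let $\mathcal L_\lambda$ be the external product of these bundles. By the Künneth formula, $R\Gamma(Y,\mathcal L_\lambda)$ is concentrated in degree zero, where it equals

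$$P=\mathcal O(G^{2g})\otimes\bigotimes_jH^0(\widetilde G,\mathcal L_{\lambda_j}).$$

Let $Z\supseteq Z_1$ be the preimages in $Y$ of $\{z\}\times H^p$ and of $(z,1)$. By Corollary 3.4.2, the map $Y\to G\times H^p$ is flat along $Z$. So both fibre squares are Tor-independent, and derived base change applies:

$$R\Gamma(Z,\mathcal L_\lambda)=P\otimes^L_{\mathcal O(G)}\mathbb C_z,\qquad R\Gamma(Z_1,\mathcal L_\lambda)=P\otimes^L_{\mathcal O(G\times H^p)}\mathbb C_{(z,1)} .$$

Let $\mathfrak z\subset\mathcal O(G)$ be the ideal of $z$. In degree zero we obtain

$$H^0(Z,\mathcal L_\lambda)=P/\mathfrak zP,\qquad H^0(Z_1,\mathcal L_\lambda)=P/(\mathfrak z+\mathfrak a)P .$$

The $G$-invariants of these spaces are $\mathcal O(\widetilde{\mathcal A})_\lambda$ and $\mathcal O(\mathcal A)_\lambda$. Taking invariants is exact, and $\mathfrak a$ consists of invariant functions. The first assertion follows.

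The same base change, applied to the smooth map $\widetilde G\to H$, gives

$$P/\mathfrak aP=\mathcal O(G^{2g})\otimes\bigotimes_jH^0(G\times_BU,\mathcal L_{\lambda_j}).$$

Broer [Br] proves that, for dominant $\lambda_j$, the space $H^0(T^*(G/B),\mathcal L_{\lambda_j})$ is generated by $H^0(G/B,\mathcal L_{\lambda_j})$ over the functions on the nilpotent cone. Through the exponential map, this says that

$$\mathcal O(G)\otimes\mathcal O(G/U)_{\lambda_j}\longrightarrow H^0(G\times_BU,\mathcal L_{\lambda_j})$$

is surjective. Hence $\mathcal O(G^{2g+p}\times(G/U)^p)_\lambda$ surjects onto $H^0(Z_1,\mathcal L_\lambda)$. Taking invariants proves the second assertion. ∎

## 4 The Weyl group action and the duality

**4.1** Section 3 gives full control of the dominant weights. We reach the remaining weights by (G4). All cluster variables are homogeneous, because the $\hat y_k$ have weight zero. So $\mathrm{up}(\mathcal A)$ is a graded subring of $\mathcal O(\mathcal A)$.

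Let $\lambda^+$ denote the dominant element of the orbit $W^p\lambda$. By (G4) and (2.1), for each $\lambda$ there is $w\in W^p$ such that $w^*$ takes functions of weight $\lambda$ to functions of weight $\lambda^+$, and

$$w^*:\mathrm{up}(\mathcal A)_\lambda\xrightarrow{\ \sim\ }\mathrm{up}(\mathcal A)_{\lambda^+}. \tag{4.1}$$

**4.2 The proof of Theorem 1.2.1.** We prove the following more precise form.

**4.2.1 Theorem** (= Theorem 1.2.1). *Assume (1.1).*

1. *For dominant $\lambda$, we have $\mathrm{up}(\mathcal A)_\lambda=\mathcal O(\mathcal A)_\lambda=\mathcal R_\lambda$.*
2. *We have $\mathrm{up}(\mathcal A)=\sum_ww^*\mathcal R=\bigcap_ww^*\mathcal O(\mathcal A)$, where $w$ runs over $W^p$.*
3. *The algebra $\mathrm{up}(\mathcal A)$ is finitely generated.*

*Proof.* (1) By Proposition 3.6.1, every element of $\mathcal O(\mathcal A)_\lambda=\mathcal R_\lambda$ is the restriction of a function on $\widetilde{\mathcal A}$. So both inclusions in Proposition 3.5.1 are equalities in weight $\lambda$.

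(2) All weights of $\mathcal R$ are dominant. By (1), $\mathcal R$ is the sum of the dominant weight spaces of $\mathrm{up}(\mathcal A)$. Together with (4.1), this gives the first equality.

The ring $\mathrm{up}(\mathcal A)$ is stable under $W^p$ and lies in $\mathcal O(\mathcal A)$, so it lies in the intersection. Conversely, the intersection is graded by (2.1). Let $f$ be an element of it of weight $\lambda$, and take $w$ as in (4.1). Then

$$w^*f\in\mathcal O(\mathcal A)_{\lambda^+}=\mathrm{up}(\mathcal A)_{\lambda^+},$$

and hence $f\in\mathrm{up}(\mathcal A)$.

(3) The algebra $\mathcal O(G/U)$ is finitely generated and $G$ is reductive, so $\mathcal R$ is finitely generated. By (2), the $W^p$-translates of a finite generating set of $\mathcal R$ generate $\mathrm{up}(\mathcal A)$. ∎

**4.3 The proof of Theorem 1.2.2.**

**4.3.1 Theorem** (= Theorem 1.2.2). *Assume (1.1). Suppose that $G=\mathrm{SL}_n$, or more generally that $\varepsilon$ has a reddening sequence. Then $(\vartheta_m)_{m\in\mathbb Z^I}$ is a basis of $\mathrm{up}(\mathcal A)$. Moreover, restriction gives an isomorphism*

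$$\mathcal O(\widetilde{\mathcal A})\big/\mathfrak a\,\mathcal O(\widetilde{\mathcal A})\simeq\mathrm{up}(\mathcal A). \tag{4.2}$$

*Proof.* For $\mathrm{SL}_n$ a reddening sequence exists by (G5). The seed $\tilde{\mathbf s}$ has full rank. So (C2) and Proposition 3.5.1 show that the functions

$$\tilde\vartheta_m=\tilde x^mF_m(\hat y),\qquad m\in\mathbb Z^I,$$

form a basis of $\mathcal O(\widetilde{\mathcal A})$ over $\mathcal O(H^p)$. The restriction of $\tilde\vartheta_m$ to $\mathcal A$ is $\vartheta_m$, which is nonzero by positivity. Both functions are homogeneous, with the same weight $\mathrm{wt}(m)$ as $x^m$.

Let $\lambda$ be dominant. The $\tilde\vartheta_m$ with $\mathrm{wt}(m)=\lambda$ form a basis of $\mathcal O(\widetilde{\mathcal A})_\lambda$ over $\mathcal O(H^p)$. By Proposition 3.6.1, the corresponding $\vartheta_m$ form a basis of $\mathcal O(\mathcal A)_\lambda$ over $\mathbb C$. This space equals $\mathrm{up}(\mathcal A)_\lambda$ by Theorem 4.2.1(1).

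For arbitrary $\lambda$, take $w$ as in (4.1). It is a cluster automorphism, so (C2) gives a bijection $\phi$ of $\mathbb Z^I$ with $w^*\vartheta_m=\vartheta_{\phi(m)}$. Comparing weights, we see that $\phi$ maps $\mathrm{wt}^{-1}(\lambda)$ bijectively onto $\mathrm{wt}^{-1}(\lambda^+)$. Hence the $\vartheta_m$ of weight $\lambda$ form a basis of $\mathrm{up}(\mathcal A)_\lambda$.

Summing over $\lambda$ proves the first assertion. The map (4.2) takes a basis to a basis, so it is an isomorphism. ∎

By (4.2), $\operatorname{Spec}\mathrm{up}(\mathcal A)$ is the special fibre of the affinization of $\widetilde{\mathcal A}$. As with $T^*(G/U)$, the Weyl group acts regularly once we pass to the affinization of the whole family.

**4.3.2 Remark.** The results of [GHKK] apply to $\mathcal A$ itself if, in some seed, the rows of the exchange matrix lie in a strictly convex cone. For $\mathrm{SL}_n$ no such seed exists, so that criterion does not give Theorem 4.3.1.

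Indeed, in such a seed the kernel of the exchange matrix contains no nonzero nonnegative vector. Every grading gives a vector in this kernel. By duality of cones, some monomial with positive exponents in all the variables has weight zero. By (2.1), $W^p$ fixes this monomial. A cluster monomial determines its factors [CKLP], so $W^p$ permutes the cluster.

By (2.1) again, all ratios $s_{j,i}^*x/x$ are powers of one function. So $s_{j,i}$ exchanges at most two variables, and their weights pair with $\alpha_i^\vee$ to $\pm1$. A variable of nonzero weight therefore has nonzero weight at only one puncture, and this weight lies in $W\omega_1\cup W\omega_{n-1}$. But the diagonal centre acts trivially on $\mathcal O(\mathcal A)$, so the sum of the weights over the punctures lies in the root lattice. This is a contradiction.

**4.3.3 Remark.** Section 3 uses only $r\ge2$ and $d\ge2$. The condition $p\ge2$ enters only when we quote (G4) and (G5). So both theorems also hold for once-punctured surfaces of genus at least two, whenever the Weyl group acts by cluster automorphisms and, for the second theorem, a reddening sequence exists. For the thrice-punctured sphere and the once-punctured torus we have $d=1$. There the proof of Proposition 3.4.1 does not apply, and we make no claim.
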